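\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\NRD}{\operatorname{NRD}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{Hardness of Sparsifying CSPs to Their Non-Redundancy\\ via Decomposition and Composition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brakensiek and Guruswami proved that every constraint satisfaction problem has sparsifiers whose size is governed, up to polylogarithmic factors, by non-redundancy (NRD). They asked whether these sparsifiers can be computed in polynomial time. We show that they cannot, assuming that sparse random XOR systems are hard to tell apart from systems that are satisfiable up to inverse-polynomial noise. Under this assumption there are a finite relation $R$ and an $\eps>0$ such that, for instances with $N$ variables, no randomized polynomial-time algorithm finds any of the following objects with $O(\NRD\cdot N^{\eps})$ constraints:
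\begin{itemize}
\item a subinstance of a $\CSP(R)$ instance with the same solutions;
\item a reweighted subinstance that approximately preserves the number of constraints violated by every assignment;
\item an equisatisfiable subinstance, for a fixed NP-complete language containing $R$.
\end{itemize}
All three objects exist with $\widetilde O(\NRD)$ constraints. The last item also answers a kernelization question of Carbonnel in the negative for kernels that work by deleting constraints. The proof decomposes one XOR system into many candidate instances and OR-composes them into a CSP whose non-redundancy we bound unconditionally.
\end{abstract}

\section{Introduction}

Many constraint systems can be thinned out without changing their meaning. Consider a system of equations $x_u=x_v$ on $N$ Boolean variables. A spanning forest has the same solutions as the whole system. A cut sparsifier with $O(N\log N)$ weighted edges even preserves, approximately, how many equations each assignment violates~\cite{BK96}. Both can be computed in polynomial time.

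For an arbitrary relation $R$, the role of forests is played by \emph{non-redundant} instances, in which no constraint follows from the others. Their maximum size on $N$ variables is denoted by $\NRD(R,N)$~\cite{BCK20}. Deleting implied constraints one at a time shows that every instance has an equivalent subinstance of at most this size. Brakensiek and Guruswami~\cite{BG25} proved that cut sparsifiers generalize as well: $\widetilde O(\NRD(R,N))$ weighted constraints suffice to approximate the number of constraints violated by every assignment.

Their construction takes exponential time, and the first open question of their paper is whether polynomial time suffices. Earlier, Carbonnel~\cite{Car22} had asked whether every CSP has a polynomial-time kernel of roughly the size of its non-redundancy. This is still listed as a major open problem in~\cite{BGP26}. The hardness of testing whether a given constraint is implied does not settle either question. An algorithm may keep everything until the instance exceeds the worst-case bound, and far beyond that bound almost all constraints are implied.

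In this work, we give a conditional negative answer to the question of Brakensiek and Guruswami. We construct a relation for which an extremal argument guarantees many redundant constraints, while removing them is as hard as refuting random XOR systems.

\subsection{Related work}

Efficient algorithms are known when the constraints have algebraic structure. Examples are kernels based on low-degree polynomials~\cite{JP19,CJP20} or on Mal'tsev embeddings~\cite{LW20}, and sparsifiers for constraints over Abelian groups~\cite{KPS25}. These algorithms return a subset of the given constraints. Brakensiek et al.~\cite{BGJLW25} showed that every rational number that is at least one occurs as a non-redundancy exponent and, conditionally, as a kernelization exponent. We are not aware of an earlier lower bound that exceeds the non-redundancy by a polynomial factor.

Kernel lower bounds are usually proved by composition under the assumption $\mathrm{NP}\not\subseteq\mathrm{coNP}/\mathrm{poly}$~\cite{BJK14,DM14}. These arguments also apply to co-nondeterministic algorithms. Such an algorithm can guess an unsatisfiable subinstance with at most $\NRD$ constraints, so the arguments do not reach beyond non-redundancy.

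Our reduction resembles a variant due to Heeger, Nichterlein, and Niedermeier~\cite{HNN23}. They begin with a \emph{single} hard instance, decompose it into many, and OR-compose the pieces so that a parameter of the result is small compared with its size. An algorithm whose guarantee is stated in terms of this parameter then solves the original instance too quickly. They obtain running time lower bounds for problems in P. We consider a guarantee on the size of the output, with non-redundancy as the parameter. We use none of their fine-grained hypotheses.

Several of our tools are known. Conditional non-redundancy was defined in~\cite{BG25}. Padding by selector variables, variables that hold copies of other variables, and witnesses that certify the absence of short cycles appear in~\cite{BGJLW25}. Techniques from locally decodable codes were applied to non-redundancy in~\cite{BG25,BCG26}. We also use the induced matchings of Ruzsa and Szemer\'edi~\cite{RS78} and a Kikuchi graph argument~\cite{WEM19,AGKM23}. Our main new ingredient is a finite set of rules that limits the noise in \emph{every} sufficiently large non-redundant instance (Lemma~\ref{lem:marks}).

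\subsection{Our Results \& Technique}

Our assumption, Hypothesis~\ref{hyp:xor} below, follows from the sparse Learning Parity with Noise (LPN) assumption with inverse-polynomial noise. The main result is as follows; Table~\ref{tab:results} compares it with the existential bounds.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:xor}. There are a finite relation $R$, a finite language $\Gamma\ni R$ with $\CSP(\Gamma)$ NP-complete, and constants $c,\eps>0$ such that $\NRD(R,N)\le\NRD(\Gamma,N)=O(N^c)$, but no randomized polynomial-time algorithm computes any of the following with $O(N^{c+\eps})$ constraints:
\begin{enumerate}
\item an equivalent subinstance of a given instance of $\CSP(R)$,
\item a $\xi$-sparsifier of a given instance of $\CSP(R)$, for any fixed $0<\xi<1$,
\item an equisatisfiable subinstance of a given instance of $\CSP(\Gamma)$.
\end{enumerate}
\end{theorem}

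\begin{table}[t]
\centering
\caption{Number of constraints for the relation and the language of Theorem~\ref{thm:main}.}\label{tab:results}
\medskip
\begin{tabular}{lll}
\toprule
object & exists with & not computable in polynomial time with\\
\midrule
equivalent subinstance & $O(N^c)$ & $O(N^{c+\eps})$\\
$\xi$-sparsifier & $O(N^c\log^6N)$ \cite{BG25} & $O(N^{c+\eps})$\\
equisatisfiable subinstance & $O(N^c)$ & $O(N^{c+\eps})$\\
\bottomrule
\end{tabular}
\end{table}

The relation has a large domain and arity, and $\eps$ is small. The theorem does not cover kernels that replace the input by an unrelated instance. For those, Carbonnel's question remains open.

\paragraph{Framework.}
We split the equations of an XOR system into color classes and flip the right-hand sides of one random class $b^*$. Every color $b$ now gives a candidate system, obtained by flipping class $b$. Candidate $b^*$ consists of input equations. If the input is random, then the list of candidates carries no information about $b^*$.

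We compose the candidates into one CSP instance in which the constraints of color $b$ are non-redundant whenever candidate $b$ is nearly satisfiable. A small equivalent subinstance has room for only a few complete colors. Checking whether $b^*$ is one of them distinguishes nearly satisfiable inputs from random ones.

For this to contradict anything, the composed instance must be much larger than the non-redundancy of the relation. If many candidates had exact solutions, then these solutions would span an impossibly good locally decodable code. However, exact solutions can be found by Gaussian elimination, so we must allow a witness to \emph{mark} some equations and ignore them. The difficulty is that non-redundancy is a maximum over all instances. A gadget that merely counts marks can be left out of an instance.

We therefore tie the marks to the witness's own task. A witness must encode its color by a large set of variables, and each mark forces it to write a copy of this set into a shared table. Two marks force so many equalities that only a few colors can make substantial use of both. The Cauchy--Schwarz inequality then shows that marks are rare, which is enough for the coding bound.

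\subsection{Preliminaries and Notation}

We write $[n]=\{1,\dots,n\}$. Logarithms are to base two. Implied constants may depend on the fixed relation and on the fixed parameters of the construction.

\paragraph{Problem definitions.}
A \emph{language} $\Gamma$ is a finite set of relations over a finite domain. An instance of $\CSP(\Gamma)$ is a set of constraints, each applying a relation of $\Gamma$ to a tuple of variables. A \emph{subinstance} is a subset of the constraints, and it is \emph{equivalent} if it has the same solutions. A \emph{witness} for a constraint is an assignment that violates this constraint and no other. An instance is \emph{non-redundant} if every constraint has a witness. The largest size of such an instance on $N$ variables is $\NRD(\Gamma,N)$.

A \emph{$\xi$-sparsifier} is a subinstance with positive weights such that, for every assignment, the violated weight is within a factor $1\pm\xi$ of the number of violated constraints of the whole instance. In the convention of~\cite{BG25}, which counts satisfied constraints, this is a sparsifier for the complement of the relation. A randomized algorithm for any of these objects must succeed with probability at least $2/3$.

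\paragraph{Hypothesis.}
A \emph{$k$-XOR system} consists of $m$ equations $s_{w_1}+\dots+s_{w_k}=\beta$ over $\F_2$ in unknowns $s_1,\dots,s_n$. In a \emph{random} system, each equation independently has a uniform tuple of $k$ distinct indices and a uniform right-hand side. A system is \emph{$\delta$-nearly satisfiable} if some assignment violates at most $n^{-\delta}m$ equations. A \emph{$\delta$-refuter} is a randomized polynomial-time algorithm that accepts every $\delta$-nearly satisfiable system with probability at least $1/2$, and accepts a random system with probability $o(1)$.

\begin{hypothesis}[Noisy XOR]\label{hyp:xor}
There are an even $k\ge8$ and a $\delta>0$ such that, for every $\rho>0$, there is no $\delta$-refuter for $k$-XOR systems with $m=\lceil n^{k/2-\rho}\rceil$ equations.
\end{hypothesis}

Assumptions of this kind go back to Feige~\cite{Fei02} and Alekhnovich~\cite{Ale03}. A $\delta$-refuter distinguishes random systems from planted systems with noise rate $n^{-2\delta}$, and thus breaks decisional sparse LPN with these parameters. Sparse LPN with inverse-polynomial noise underlies, for example, a cryptosystem of Applebaum, Barak, and Wigderson~\cite{ABW10}. For small $\delta$, the best refutation algorithms we know take time $2^{n^{\Omega(1)}}$~\cite{RRS17}, and sum-of-squares refutations need polynomial degree~\cite{KMOW17}.

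\paragraph{Combinatorial tools.}
We use two classical facts.
\begin{itemize}
\item (Shearer~\cite{CGFS86}.) If every projection of a set of $q$-tuples to $s\ge1$ positions has at most $X$ elements, then the set has at most $X^{q/s}$ elements.
\item (Behrend~\cite{Beh46}.) In time polynomial in $n$, one can construct a set $S\subseteq[n]$ of size $n^{1-o(1)}$ in which $\sigma+\sigma'=2\sigma''$ implies $\sigma=\sigma'=\sigma''$.
\end{itemize}

\section{Framework}\label{sec:framework}

The reduction has three steps.
\begin{enumerate}
\item Decompose one XOR system into a list of candidates, hiding the relevant one at a random position (Section~\ref{sec:decomp}).
\item Compose the list into one CSP instance that is polynomially larger than the non-redundancy of its relation (Section~\ref{sec:application}).
\item Run the assumed algorithm and inspect the constraints of the hidden candidate.
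\end{enumerate}

For the second step, it helps to prescribe a separate bound on the number of variables in each position of a constraint. We use the following version of conditional non-redundancy.

\begin{definition}[scheme]
A \emph{scheme} consists of a finite set $J$ of at least two \emph{roles}, a finite domain $D_j$ and an integer weight $\omega_j\ge1$ for every $j\in J$, and sets $Q^*\subseteq Q\subseteq\prod_jD_j$.

An \emph{instance} is a set $E\subseteq\prod_jV_j$ of \emph{edges}, where the $V_j$ are disjoint sets of variables. Its \emph{order} is the least positive integer $\ell$ with $|V_j|\le\ell^{\omega_j}$ for all $j$. An assignment maps each $V_j$ to $D_j$. It is \emph{valid} if it maps every edge into $Q$. An edge that it maps into $Q^*$ is \emph{active}. A valid assignment \emph{isolates} $e$ if $e$ is the only active edge.

An instance is \emph{isolable} if each edge is isolated by some assignment. We write $I(\ell)$ for the largest size of an isolable instance of order at most $\ell$.
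\end{definition}

Every scheme can be turned into an ordinary relation.

\begin{proposition}\label{prop:padding}
Consider a scheme with $I(\ell)=O(\ell^{\nu})$, where $\nu>0$. Let $q=1+\sum_j\omega_j$, let $r$ be an integer larger than $|J|$ and $\nu$, and let $c=r+\nu/q$. There is a finite relation $R$ with the following properties.
\begin{enumerate}
\item $\NRD(R,N)=O(N^c)$.
\item From $\ell$ and an instance $E$ of order at most $\ell$, one can compute in time $\ell^{O(1)}$ an instance $\widehat E$ of $\CSP(R)$ with $O(\ell^q)$ variables and one constraint $(e,z)$ for each $e\in E$ and $z\in[\ell]^{r\times q}$. If some assignment isolates $e$, then every constraint $(e,z)$ has a witness.
\end{enumerate}
\end{proposition}

\begin{proof}
The relation has three kinds of positions.
\begin{itemize}
\item For each $j\in J$ there is a \emph{core position} with domain $D_j$.
\item For each $(x,y)\in[r]\times[q]$ there is a \emph{bit position} with domain $\{0,1\}$.
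\item For each $x\in[r]$ there is a \emph{copy position} that copies the positions $(x,1),\dots,(x,q)$. For each $x\in[r]$, $j\in J$, and $Y\subseteq[q]$ of size $q-\omega_j$, there is a copy position $(x,j,Y)$ that copies $j$ and the positions $(x,y)$ with $y\in Y$. The domain of a copy position is the product of the domains it copies.
\end{itemize}
The domain of $R$ is the union of all these domains. A tuple belongs to $R$ if
\begin{itemize}
\item[(R1)] every entry lies in the domain of its position, and all copies are correct,
\item[(R2)] the core entries form a tuple of $Q$, and
\item[(R3)] the core entries do not form a tuple of $Q^*$, or some bit entry is $0$.
\end{itemize}

We first prove the second property. Use the variables of $E$ in the core positions and $\ell$ new variables for each bit position. The constraint $(e,z)$ takes its core variables from $e$ and its bit variables according to $z$. Each copy position has one variable for every tuple of variables that it may copy, which gives at most $\ell^q$ variables. Given an assignment that isolates $e$, set exactly the bit variables selected by $z$ to $1$ and fill in the copies. The result violates only $(e,z)$.

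For the first property, take a non-redundant instance on $N$ variables and fix a witness for each constraint. Together, (R1) and (R2) form a conjunction of $O(1)$ conditions, each involving at most $|J|$ positions. If a witness violates such a condition on its constraint, then no other constraint has the same variables in those positions. Hence there are $O(N^{|J|})$ constraints of this kind, and we discard them. The remaining witnesses satisfy (R1) and (R2) on all constraints.

Give each position its own copy of the $N$ variables. Then identify two variables of the same position if they agree under all remaining witnesses. The constraints stay distinct, because the witnesses distinguish them. By (R1), a variable in a copy position now determines the variables that it copies.

A \emph{class} is a maximal set of constraints with the same bit variables. There are at most $N^r$ classes, since the bit variables are determined by $r$ copy variables. The witness of a constraint sets all bit variables of its class to $1$. Therefore the cores of the constraints in a class are distinct and form an isolable instance of the scheme.

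Let $\ell=\lceil N^{1/q}\rceil$ and let $\lambda\ge\ell$ be an integer. Consider the classes that use more than $\lambda^{\omega_j}$ variables in a fixed role $j$. For every copy position $(x,j,Y)$, the tuple of bit variables of such a class in $\{x\}\times Y$ is copied by more than $\lambda^{\omega_j}$ variables. So there are at most $N/\lambda^{\omega_j}$ such tuples. By Shearer's inequality, the number of choices for the bit variables in $\{x\}\times[q]$ is at most
\[
\left(\ell^q/\lambda^{\omega_j}\right)^{q/(q-\omega_j)}=\ell^q(\ell/\lambda)^{\omega_jq/(q-\omega_j)}\le\ell^q\cdot\ell/\lambda .
\]
Thus at most $|J|\,\ell^{qr}(\ell/\lambda)^r$ classes have order larger than $\lambda$. Since $r>\nu$, the number of remaining constraints is at most
\[
N^rI(\ell)+\sum_{i\ge0}|J|\,\ell^{qr}2^{-ir}I(2^{i+1}\ell)=O(\ell^{qr+\nu})=O(N^c).\qedhere
\]
\end{proof}

We now define the first two steps of the reduction. Fix $k$, $\delta$, and the number $m=m(n)$ of equations.

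\begin{definition}[hiding OR-decomposition]
A \emph{hiding OR-decomposition} is a randomized polynomial-time algorithm that maps a system $\Phi$ to a list $\Psi_1,\dots,\Psi_B$ of instances of a decision problem and an index $b^*\in[B]$, where $B=B(n)$, such that
\begin{itemize}
\item if $\Phi$ is $\delta$-nearly satisfiable, then $\Psi_{b^*}$ is a yes-instance with probability $1-o(1)$, and
\item if $\Phi$ is random, then $b^*$ is uniform and independent of the list.
\end{itemize}
\end{definition}

\begin{definition}[$\mu$-composition]
A \emph{$\mu$-composition} of such a decomposition into a scheme is a polynomial-time algorithm that receives the list, but not $b^*$. It computes an instance $E$ of order at most $\ell=n^{\Theta(1)}$ and a partition $E=E_1\cup\dots\cup E_B$ such that
\begin{itemize}
\item if $\Psi_b$ is a yes-instance, then every edge of $E_b$ is isolated in $E$ by some assignment, and
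\item if $\Phi$ is random, then $|E_{b^*}|\ge\ell^{\mu-o(1)}/B$ with probability $1-o(1)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:framework}
Suppose that a hiding OR-decomposition has a $\mu$-composition into a scheme with $I(\ell)=O(\ell^\nu)$, where $0<\nu<\mu$. Let $R,q,r,c$ be as in Proposition~\ref{prop:padding}, and let $\eps=(\mu-\nu)/(2q)$. If a randomized polynomial-time algorithm computes equivalent subinstances for $\CSP(R)$ with $O(N^{c+\eps})$ constraints, then there is a $\delta$-refuter.
\end{theorem}

\begin{proof}
Given $\Phi$, apply the decomposition and the composition, and run the algorithm on $\widehat E$. Accept if the output respects the algorithm's size bound and contains every constraint $(e,z)$ with $e\in E_{b^*}$.

Suppose that $\Phi$ is $\delta$-nearly satisfiable. With probability $1-o(1)$, all these constraints have witnesses, and hence belong to every equivalent subinstance. So we accept with probability at least $2/3-o(1)$. Small inputs can be handled by exhaustive search.

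Suppose that $\Phi$ is random. Call $b$ \emph{saved} if the output respects the size bound, $|E_b|$ reaches the threshold $\ell^{\mu-o(1)}/B$, and the output contains all constraints $(e,z)$ with $e\in E_b$. Since $N=O(\ell^q)$, the size bound is $O(\ell^{qr+(\mu+\nu)/2})$. Each saved index accounts for at least $\ell^{qr+\mu-o(1)}/B$ constraints, so only $o(B)$ indices are saved. The set of saved indices is independent of $b^*$. If we accept, then $b^*$ is saved or $|E_{b^*}|$ is below the threshold. Both events have probability $o(1)$.
\end{proof}

\begin{corollary}\label{cor:framework}
In the setting of Theorem~\ref{thm:framework}, let $\Gamma$ consist of $R$ and all relations of arity at most $|J|+1$ over its domain. Then $\CSP(\Gamma)$ is NP-complete and $\NRD(\Gamma,N)=O(N^c)$. The conclusion of the theorem also holds for algorithms that compute $\xi$-sparsifiers for $\CSP(R)$ with $\xi<1$, and for algorithms that compute equisatisfiable subinstances for $\CSP(\Gamma)$.
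\end{corollary}

\begin{proof}
A $\xi$-sparsifier with $\xi<1$ is an equivalent subinstance once its weights are dropped. The language $\Gamma$ expresses 3-SAT. The added relations allow only $O(N^{|J|+1})=O(N^c)$ distinct constraints, which gives the bound on $\NRD(\Gamma,N)$.

For the last claim, add constraints to $\widehat E$ which say that some edge of $E$ is active and that each bit position has a variable with value $1$. To do so, introduce a variable for each edge that may be $1$ only if the edge is active, and express each disjunction by a chain of ternary constraints. This needs $O(|E|+\ell)=O(\ell^q)$ new variables. The new instance is unsatisfiable, since the added constraints force some $(e,z)$ to violate (R3). On the other hand, the witnesses constructed in Proposition~\ref{prop:padding} extend to satisfy all added constraints. So if $e$ can be isolated, then every equisatisfiable subinstance contains all constraints $(e,z)$. The proof of Theorem~\ref{thm:framework} now applies unchanged.
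\end{proof}

\section{Noisy XOR is OR-decomposable}\label{sec:decomp}

From now on, fix an even $k=2h\ge8$ and a $\delta>0$. Define the constants
\[
\alpha=\max\{2,\lceil8/\delta\rceil\},\qquad\rho=\frac{h-3}{\alpha},\qquad t=\alpha h,\qquad\mu=(\alpha-1)h+9 .
\]
For an integer $\ell\ge2$, let
\[
K=\ell^3,\qquad A=\ell^{\alpha-1},\qquad G=A^h/K,\qquad M=GK^4=A^hK^3=\ell^\mu .
\]
Each of these is a positive integer power of $\ell$.

We consider systems with $m=\lceil n^{h-\rho}\rceil$ equations, where $n$ is sufficiently large. In the reduction we choose $\ell=\lceil(2n)^{1/\alpha}\rceil$ and a prime $P$ with $K/2\le P\le K$. We set $B=\lfloor P/3\rfloor$ and $G_0=\lfloor G/\log\ell\rfloor$, and we identify $\F_P$ with $[P]$.

A \emph{slot} is a triple $(g,d,b)\in[G_0]\times\F_P\times[B]$. We call $g$ its \emph{group} and $b$ its \emph{color}. An \emph{array} holds one equation in every slot. It is a yes-instance if some assignment violates at most $t$ equations in each group. For an array $\Psi$, let $\Psi_b$ be the array obtained by flipping the right-hand sides in all slots of color $b$. The list $\Psi_1,\dots,\Psi_B$ determines $\Psi$.

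\begin{lemma}\label{lem:decomp}
There is a hiding OR-decomposition whose list is $\Psi_1,\dots,\Psi_B$ for an array $\Psi$. If the input is random, then the equations of $\Psi$ are independent random equations.
\end{lemma}

\begin{proof}
We have $GK^2=\ell^{(\alpha-1)h+3}=\Theta(m)$, so there are $O(m/\log\ell)$ slots, which is at most $m$. Fill the slots with equations of $\Phi$, drawn uniformly without replacement. Choose $b^*\in[B]$ uniformly and flip the right-hand sides of color $b^*$. Call the result $\Psi$. Then $\Psi_{b^*}$ is the array before the flip.

Suppose that some assignment violates at most an $n^{-\delta}$ fraction of $\Phi$. By the choice of $\alpha$, we have $n^{-\delta}\le\ell^{-7}$. There are at most $\ell^t$ groups, each with at most $K^2=\ell^6$ slots. Hence the probability that some group receives $t+1$ violated equations is at most $\ell^t(\ell^6\cdot\ell^{-7})^{t+1}=1/\ell$.

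If $\Phi$ is random, then for each value of $b^*$ the array $\Psi$ consists of independent random equations. Thus $\Psi$ is independent of $b^*$.
\end{proof}

\section{Application to Sparsification}\label{sec:application}

We define a scheme (Section~\ref{sec:scheme}), give a $\mu$-composition into it (Section~\ref{sec:composition}), and show that its isolable instances have $O(\ell^{\mu-1/100})$ edges (Section~\ref{sec:upper}).

\subsection{The scheme}\label{sec:scheme}

There are \emph{simple} roles and \emph{compound} roles; see Table~\ref{tab:roles}. The value of every simple role contains a bit called its \emph{pin}, and a variable is \emph{pinned} if this bit is $1$. The value of a compound role contains a full copy of the values of two or three simple roles. The first two of them form its \emph{index}, and its size bound is the product of their size bounds. We use the same letter for a simple role and for a variable in that role.

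\begin{table}[t]
\centering
\caption{The roles. The size bound of role $j$ is $\ell^{\omega_j}$. The last column lists the content of a value apart from pins and copies.}\label{tab:roles}
\medskip
\begin{tabular}{llll}
\toprule
role & copies & size bound & further content\\
\midrule
$b$ (color), $d$ (slope), $i$ & & $K$ each & \\
$g$ (group) & & $G$ & \\
$u$ & & $K$ & a bit $x$\\
$v$ & & $K$ & a bit $y$\\
$p$ (point) & & $K^2$ & a flag\\
$w_1,\dots,w_k$ & & $A\ell$ each & a bit $s$\\
$a_1,\dots,a_k$ & & $A$ each & \\
\midrule
batch & $g,d$ & $GK$ & a mark in $\{0,\dots,t\}$\\
cell & $g,p$ & $GK^2$ & bits $c_1,\dots,c_t$\\
line & $d,u$ & $K^2$ & a flag\\
incidence & $d,p,u$ & $K^3$ & \\
link & $b,v,u$ & $K^2$ & \\
\bottomrule
\end{tabular}
\end{table}

We call $\{1,\dots,h\}$ and $\{h+1,\dots,k\}$ the two \emph{halves}. The following sets of roles are \emph{keys}:
\begin{itemize}
\item the three \emph{tight} keys $\{b,g,d,p\}$, $\{b,g,d,u,i\}$, and $\{b,g,d,v,i\}$;
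\item for either half, every set that consists of $b,u,i$ and one of $w_j,a_j$ for each $j$ in that half.
\end{itemize}
The size bounds in a tight key multiply to $M$, and every index is contained in a tight key.

The set $Q$ consists of the tuples in which all copies are correct and the following rules hold.
\begin{itemize}
\item[(Q1)] If all roles of some key are pinned, then all simple roles are pinned.
\item[(Q2)] If $d$ and $u$ are pinned, then the point is flagged. If $p$ is pinned, then the line is flagged. If the point and the line are both flagged, then $p$ is pinned or both $d$ and $u$ are pinned.
\item[(Q3)] The color $b$ is pinned if and only if $x(u)=y(v)=1$.
\item[(Q4)] If the mark is $\tau\ge1$, then $x(u)=c_\tau$.
\item[(Q5)] If the mark is $0$, then $s(w_1)+\dots+s(w_k)$ equals the pin of $b$ in $\F_2$.
\end{itemize}
The set $Q^*$ consists of the tuples of $Q$ in which all simple roles are pinned. The domains and rules depend only on $k$ and $\delta$.

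\subsection{The composition}\label{sec:composition}

\begin{lemma}\label{lem:composition}
The decomposition of Lemma~\ref{lem:decomp} has a $\mu$-composition into the scheme.
\end{lemma}

\begin{proof}
For an equation of $\Psi$ with indices $w_1,\dots,w_k$, let $a_j=w_j\bmod A$. Discard a slot if another slot of the same color has the same tuple $(a_1,\dots,a_h)$ or the same tuple $(a_{h+1},\dots,a_k)$. Let $S\subseteq[B]$ be Behrend's set.

Create one edge for every remaining slot $(g,d,b)$, every $\sigma\in S$, and every $i\in\F_P$. Its variables in the roles $g,d,b,i$ are these values. Moreover,
\[
u=b+\sigma\in[P],\qquad v=b+2\sigma\in[P],\qquad p=(i,\;u+di)\in\F_P^2 .
\]
Thus $p$ lies on the line with slope $d$ and intercept $u$. The variables $w_j$ and $a_j$ come from the equation in the slot. The only exception is role $w_1$, where we use the pair $(w_1,\beta)$, with $\beta$ the right-hand side in $\Psi$. In a compound role, the variable is the tuple of the simple variables that it copies. Let $E_b$ be the set of edges of color $b$.

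All size bounds hold, because $2n\le A\ell$ and each of the pairs $(d,p)$ and $(b,v)$ determines $u$. Every key determines the edge. For a tight key this follows from the formulas above. Any other key determines $b$, $\sigma$, $i$, and the residues $a_j$ of one half, and at most one remaining slot of color $b$ has these residues.

Suppose that $\Psi_{b_0}$ is a yes-instance, with assignment $(s_1,\dots,s_n)$, and let $e\in E_{b_0}$. We construct an assignment that isolates $e$.
\begin{itemize}
\item Pin exactly the simple variables of $e$. Since keys determine edges, (Q1) holds and only $e$ has all its simple variables pinned.
\item Flag the points on the line of $e$ and the lines through the point of $e$. Two distinct lines share at most one point, so (Q2) holds.
\item Set $x(u)=1$ exactly for $u\in b_0+S$, and $y(v)=1$ exactly for $v\in b_0+\{2\sigma:\sigma\in S\}$. Edges of color $b_0$ then have $x(u)=y(v)=1$. Conversely, suppose that $b+\sigma=b_0+\sigma'$ and $b+2\sigma=b_0+2\sigma''$. Then $\sigma+\sigma'=2\sigma''$, so $\sigma=\sigma'$ and $b=b_0$. Hence (Q3) holds. This is the construction of~\cite{RS78}.
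\item In each group, at most $t$ batches $(g,d)$ contain a slot whose equation in $\Psi_{b_0}$ is violated. Give them distinct marks in $[t]$, and give all other batches mark $0$. If $(g,d)$ has mark $\tau\ge1$, set $c_\tau(g,p)=x(u)$, where $u$ is the intercept of the line of slope $d$ through $p$. Set the unused bits to $0$. Then (Q4) holds.
\item Set $s((w,\beta))=s_w+\beta$ in role $w_1$, and $s(w)=s_w$ in the other roles $w_j$. The right-hand side in $\Psi_{b_0}$ differs from $\beta$ exactly in color $b_0$. Hence (Q5) holds.
\end{itemize}
Filling in the copies completes the assignment.

Finally, let $\Phi$ be random. Each residue modulo $A$ belongs to at most $\ell$ indices, and $n=\Theta(A\ell)$. So a half of a random equation has prescribed residues with probability $O(A^{-h})$. A slot is therefore discarded with probability $O(G_0K/A^h)=O(1/\log\ell)$. By Markov's inequality, at least half of the slots of color $b^*$ remain with probability $1-o(1)$. In that case
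\[
|E_{b^*}|\ge\tfrac12G_0P\cdot|S|\cdot P=GK^3\ell^{-o(1)}=\ell^{\mu-o(1)}/B.\qedhere
\]
\end{proof}

\subsection{Isolable instances are small}\label{sec:upper}

In this section $\ell\ge2$ is arbitrary, and so is the instance; it need not resemble the one above. The \emph{density} of a set of edges is its size divided by $M$. We first recover some of the intended structure.

\begin{lemma}\label{lem:clean}
Every isolable instance of order at most $\ell$ and density $\gamma>0$ contains, after identifying some variables, an edge set $E$ of density $\Omega(\gamma^{24})$ with the following properties.
\begin{itemize}
\item[(P1)] Every key determines the edge.
\item[(P2)] In every compound role, the index determines the variable. Each of the pairs $(d,p)$ and $(b,v)$ determines $u$.
\item[(P3)] For each color $b$ of $E$ there is a valid assignment $\psi_b$ that pins $b$ and no other color of $E$.
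\item[(P4)] For any two distinct pairs $(d,u)$ and $(d',u')$, at most one point occurs in an edge with each of them.
\end{itemize}
\end{lemma}

\begin{proof}
Identify two variables of the same role if they agree under all valid assignments. The edges stay distinct and the instance stays isolable. Each compound variable now determines the simple variables that it copies. If two distinct edges agreed on a key, then by (Q1) an assignment isolating one of them would make the other active. This proves (P1), and in particular $\gamma\le1$.

Consider a compound role with size bound $X$. Call an index pair \emph{crowded} if more than $10/\gamma$ variables of this role copy it. There are at most $\gamma X/10$ crowded pairs. Each of them lies in at most $M/X$ edges, since the index is part of a tight key. Deleting the edges with a crowded pair in any of the five compound roles leaves density at least $\gamma/2$. Next, for every compound role and index pair, choose independently and uniformly one of the variables that copy the pair. Keep the edges that use only chosen compound variables. Each edge is kept with probability at least $(\gamma/10)^5$. Some choice therefore leaves density $\Omega(\gamma^6)$. Now the index determines the compound variable, and the incidence and link roles give the rest of (P2).

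We use the following step twice. Split the key $\{b,g,d,p\}$ into two parts, where the size bounds of the first part multiply to $X$. A \emph{slice} is the set of edges with given variables in the second part. Allowing empty slices, there are $M/X$ of them. Choose a slice uniformly at random, and keep every edge whose first part occurs in that slice. By (P1), a first part that occurs in $D$ edges occurs in $D$ slices, and so its edges are kept with probability $DX/M$. There are at most $X$ first parts. By the Cauchy--Schwarz inequality, the expected number of kept edges is
\[
\sum D^2X/M\ \ge\ \Bigl(\sum D\Bigr)^2/M .
\]
Hence, for some slice, the new density is at least the square of the old one.

First apply this step with first part $\{b\}$. Each remaining color $b$ has an edge in the chosen slice. Let $\psi_b$ isolate this edge in the original instance. It pins the variables $g,d,p$ of the slice. If it pinned a second color of the slice, then a second edge would be active by (Q1). This proves (P3).

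Then apply the step with first part $\{d,p\}$. By (P2), each remaining triple $(d,u,p)$ occurs in the chosen slice, so it suffices to prove (P4) within the slice. There, $b$ and $g$ are fixed. Suppose that two lines $L\ne L'$ and two points $p\ne p'$ give four edges $(L,p)$, $(L,p')$, $(L',p)$, and $(L',p')$. Take an assignment that isolates $(L,p)$. Rule (Q2) on the second and third edge flags $p'$ and $L'$. On the fourth edge it then implies that $p'$ or the slope of $L'$ is pinned. By (Q1), the second or the third edge is active, a contradiction.

The final density is $\Omega((\gamma^6)^4)$.
\end{proof}

Let $E$ be as in Lemma~\ref{lem:clean}. For a color $b$, let $U_b$ be the set of variables $u$ that occur in an edge with $b$. For a group $g$, let $\mathcal I_g$ be the set of triples $(d,u,p)$ that occur in an edge with $g$. The next lemma is the central step. It bounds the marks of $\psi_b$ on edges of \emph{all} colors, provided that these edges meet $U_b$.

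\begin{lemma}\label{lem:marks}
Let $Z$ be the number of tuples $(b,g,d,u,p)$ such that $(d,u,p)\in\mathcal I_g$, $u\in U_b$, and $\psi_b$ gives the batch $(g,d)$ a nonzero mark. Then $Z\le\sqrt2\,t\,M/\sqrt K$.
\end{lemma}

\begin{proof}
Fix a group $g$ and a mark $\tau\ge1$. Let $D(b,p)$ count the pairs $(d,u)$ such that $(d,u,p)\in\mathcal I_g$, $u\in U_b$, and $\psi_b$ gives $(g,d)$ the mark $\tau$. By (P2), these pairs have distinct slopes. Therefore $\sum_{b,p}D(b,p)\le K^4$, and
\[
\sum_{b,p}D(b,p)^2\le K^4+\sum_{d\ne d'}X(d,d'),
\]
where $X(d,d')$ is the number of pairs $(b,p)$ for which both $d$ and $d'$ contribute to $D(b,p)$. We show that $X(d,d')\le K^2$.

Fix $d\ne d'$. Form a graph on the variables of role $u$ by joining $u$ and $u'$ whenever $(d,u,p)$ and $(d',u',p)$ lie in $\mathcal I_g$ for some $p$. By (P4), the ordered pair $(u,u')$ determines $p$. Let $\mathcal B$ be the set of colors $b$ for which $\psi_b$ gives both $(g,d)$ and $(g,d')$ the mark $\tau$. Summing over the connected components $C$ of the graph, we get
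\begin{equation}\label{eq:components}
X(d,d')\le\sum_C\sum_{b\in\mathcal B}|U_b\cap C|^2\le\sum_C|C|\sum_{b\in\mathcal B}|U_b\cap C| .
\end{equation}
For $b\in\mathcal B$, rule (Q4) gives $x(u)=c_\tau(g,p)=x(u')$ along every edge of the graph. So under $\psi_b$ the bit $x$ is constant on each component.

Fix a component $C$. Map every pair $(b,u)$ with $b\in\mathcal B$ and $u\in U_b\cap C$ to a variable $v$ that occurs in an edge together with $b$ and $u$. We claim that this map is injective. Suppose that $(b,u)$ and $(b',u')$ have the same image $v$. By (Q3), the assignment $\psi_{b'}$ has $x(u')=y(v)=1$. Since $u$ and $u'$ lie in $C$, it also has $x(u)=1$. Rule (Q3) on the edge containing $b,u,v$ shows that $\psi_{b'}$ pins $b$. Thus $b=b'$ by (P3), and then $u=u'$ by (P2).

It follows that the last inner sum in~\eqref{eq:components} is at most $K$. Since $\sum_C|C|\le K$, we obtain $X(d,d')\le K^2$ and hence $\sum_{b,p}D(b,p)^2\le2K^4$. There are at most $K^3$ pairs $(b,p)$, so the Cauchy--Schwarz inequality gives $\sum_{b,p}D(b,p)\le\sqrt2\,K^{7/2}$. Summing over the at most $G$ groups and the $t$ marks proves the lemma.
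\end{proof}

Next we bound systems without noise. The following lemma is a variant of the known lower bounds for linear locally decodable codes with an even number of queries~\cite{KW04}. We include a proof, which combines a Kikuchi graph~\cite{WEM19,AGKM23} with the argument for two queries from~\cite{GKST06}.

\begin{lemma}\label{lem:ldc}
Let $W_1,\dots,W_k$ be disjoint sets of size at most $A\ell$, let $T$ be a finite set, and let $f\colon\bigcup_jW_j\to\F_2^T$. For each $b\in T$, let $H_b\subseteq\prod_jW_j$ satisfy the following conditions.
\begin{enumerate}
\item For every $(w_1,\dots,w_k)\in H_b$, the sum $\sum_jf(w_j)$ is the $b$-th unit vector.
\item For either half and every subset $Y$ of it, at most $A^{|Y|}$ tuples of $H_b$ have prescribed entries in the other positions of that half.
\end{enumerate}
Then $\sum_b|H_b|=O(A^h\ell\log\ell)$.
\end{lemma}

\begin{proof}
Add unused elements so that $|W_j|=A\ell$ for all $j$. Let $\Omega$ be the set of $h\times\ell$ matrices whose $j$-th row has entries in $W_j\cup W_{h+j}$. Then $|\Omega|=(2A\ell)^{h\ell}$. For a matrix in $\Omega$, let $F$ denote the sum of $f$ over its entries.

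A \emph{$b$-move} consists of a tuple $(w_1,\dots,w_k)\in H_b$, one chosen cell in each row, and entries for all other cells. Its \emph{source} is the matrix with $w_j$ in the chosen cell of row $j$. Its \emph{target} has $w_{h+j}$ there instead. The values of $F$ at the source and the target differ exactly in coordinate $b$. The number of $b$-moves is
\[
|H_b|\cdot\ell^h\cdot|\Omega|/(2A\ell)^h=|H_b|\,|\Omega|/(2A)^h .
\]

Choose a $b$-move uniformly at random and count the $b$-moves with the same source. Let $Y$ be the set of rows in which the second move chooses a different cell. There are at most $\ell^{|Y|}$ choices for its cells and at most $A^{|Y|}$ choices for its tuple. Each combination agrees with the random entries with probability $(2A\ell)^{-|Y|}$. Summing over $Y$, the expected count is at most $2^h$. The same holds for targets. By Markov's inequality, both counts are at most $2^{h+2}$ for at least half of the moves. Greedily, we find a set $\mathcal M_b$ of $b$-moves with distinct sources and distinct targets such that
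\[
|\mathcal M_b|\ge2^{-h-4}\,|H_b|\,|\Omega|/(2A)^h .
\]

Regard $\mathcal M_b$ as a matching between two disjoint copies of $\Omega$, and evaluate $F$ at a uniformly random one of these $2|\Omega|$ vertices. Reveal the matching edge containing the vertex, or the vertex itself if it is unmatched. This determines the vector $F_{-b}$ of all coordinates other than $b$, and for a matched vertex it leaves $F_b$ uniform. Hence the conditional entropy satisfies $\mathrm H(F_b\mid F_{-b})\ge|\mathcal M_b|/|\Omega|$. By the chain rule,
\[
\sum_b|\mathcal M_b|/|\Omega|\le\sum_b\mathrm H(F_b\mid F_{-b})\le\mathrm H(F)\le\log(2|\Omega|)=O(\ell\log\ell).\qedhere
\]
\end{proof}

To combine the last two lemmas, we sample so few colors that their marks miss most edges.

\begin{lemma}\label{lem:upper}
The scheme satisfies $I(\ell)=O(\ell^{\mu-1/100})$.
\end{lemma}

\begin{proof}
Take an isolable instance of order at most $\ell$ and density $\gamma>0$. Let $E$ and $Z$ be as in Lemmas~\ref{lem:clean} and~\ref{lem:marks}. A color $b'$ \emph{spoils} an edge with variables $g,d,u$ if $u\in U_{b'}$ and $\psi_{b'}$ gives $(g,d)$ a nonzero mark. Since $\{b,g,d,p\}$ is a key, at most $Z$ edges are spoiled by their own color, and there are at most $KZ$ pairs of an edge and a color that spoils it.

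Sample each color independently with probability $\theta=\ell^{-7/4}$. Call an edge \emph{clean} if its color is sampled and no sampled color spoils it. The expected number of clean edges is at least
\begin{equation}\label{eq:clean}
\theta(|E|-Z)-\theta^2KZ .
\end{equation}

Now fix the sample, and fix variables $u$ and $i$. Let $T$ be the set of sampled colors $b$ with $u\in U_b$. For a variable $w$ in one of the roles $w_j$, let $f(w)\in\F_2^T$ list the bits $s(w)$ under the assignments $\psi_{b'}$ with $b'\in T$. For $b\in T$, let $H_b$ be the set of tuples $(w_1,\dots,w_k)$ of the clean edges with variables $b,u,i$. Every clean edge with variables $u,i$ has its color in $T$, and by (P1) distinct such edges of the same color have distinct tuples.

We check the conditions of Lemma~\ref{lem:ldc}. Every $\psi_{b'}$ with $b'\in T$ gives the batch of such an edge the mark $0$. So (Q5) and (P3) give the first condition. For the second condition, let $Y$ be a subset of a half. The roles $b,u,i$, the roles $a_j$ with $j\in Y$, and the remaining roles $w_j$ of that half form a key, and there are at most $A^{|Y|}$ choices for these $a_j$.

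There are at most $K^2$ pairs $(u,i)$. Hence every sample has $O(K^2A^h\ell\log\ell)=O(M\ell\log\ell/K)$ clean edges. We compare this with~\eqref{eq:clean}. Using $\theta K=\ell^{5/4}$ and $Z=O(M\ell^{-3/2})$, we obtain
\[
|E|\le Z+\theta KZ+O\!\left(\frac{M\ell\log\ell}{\theta K}\right)=O\bigl(M\ell^{-1/4}\log\ell\bigr).
\]
Thus $\gamma^{24}=O(\ell^{-1/4}\log\ell)$, which implies $\gamma=O(\ell^{-1/100})$.
\end{proof}

Combining these results with the framework yields the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k$ and $\delta$ from Hypothesis~\ref{hyp:xor}. Since $h\ge4$, the constant $\rho$ of Section~\ref{sec:decomp} is positive. By Lemmas~\ref{lem:decomp}, \ref{lem:composition}, and~\ref{lem:upper}, the assumptions of Theorem~\ref{thm:framework} hold with $\nu=\mu-1/100$. That theorem and Corollary~\ref{cor:framework} provide $R$, $\Gamma$, $c$, and $\eps$. They also show that an algorithm for any of the three tasks gives a $\delta$-refuter for systems with $\lceil n^{k/2-\rho}\rceil$ equations, which contradicts the hypothesis.
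\end{proof}

\section{Conclusion}

Under the Noisy XOR hypothesis, the sparsifiers that can be found in polynomial time are, for some relations, polynomially larger than those that exist. The hypothesis enters only in the last step; the bound on non-redundancy and the reduction are unconditional.

Several questions remain. Our copy variables need a large domain. Is there a Boolean relation with the same behavior? Can the lower bound be extended to kernels that rewrite the instance? Finally, can the hypothesis be replaced by a generic one, such as the existence of injective one-way functions?

\end{document}
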